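\documentclass[a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb,enumitem,mathtools}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\RK}{RK}
\DeclareMathOperator{\VK}{VK}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Ped}{Ped}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\newcommand*{\Grd}{\mathcal G}
\newcommand*{\Fol}{\mathcal F}
\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Mat}{\mathbb M}
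\newcommand*{\Comp}{\mathbb K}
\newcommand*{\dd}{\,\textup{d}}
\newcommand*{\Cstar}{$C^*$\nobreakdash-}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\pair}[2]{\langle#1,#2\rangle}
\newcommand*{\defeq}{\coloneqq}

\begin{document}

\title{Null traces and the existence of projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which stable \Cstar algebras contain an approximate unit of projections, answering a question of Emerson and Meyer. A separable \Cstar algebra is Morita equivalent to a unital one if and only if its primitive ideal space is quasi-compact and no non-zero quasitrace vanishes on its $\K_0$-group. This gives a necessary and sufficient condition for a cocompact proper groupoid action to have enough equivariant vector bundles, which is purely topological for totally disconnected stabilisers. We also show that the \Cstar algebra of an \'etale groupoid with quasi-compact orbit space is Morita equivalent to a unital one unless some invariant measure is null-homologous. This applies to all homologically taut foliations.
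\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A class in the $\K$-theory of a \Cstar algebra is a formal difference of projections. If the algebra has no unit, these projections live over its unitalisation, and the algebra itself may contain no non-zero projection, even after stabilising. For the \Cstar algebra of a groupoid, this means that there may be many $\K$-theory classes but few vector bundles.

Heath Emerson and Ralf Meyer meet this problem in their study of equivariant representable $\K$-theory (\cite{EM}). Let $X$ be a proper cocompact space for a locally compact groupoid~$\Grd$. They show that equivariant vector bundles compute the equivariant $\K$-theory of~$X$ if the stabilisation of $C^*(\Grd\ltimes X)$ has an approximate unit of projections. Their article closes by asking which stable \Cstar algebras have one. They find an obstruction in the topology of the primitive ideal space, and they observe that Dixmier--Douady classes of infinite order give another.

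In this article, we answer the question for all separable \Cstar algebras. Call a non-zero, densely finite quasitrace on~$A$ \emph{null} if it vanishes on $\K_0(A)$. A full projection has positive trace, so that a null quasitrace rules out full projections. Our main result, Theorem~\ref{the:main}, says that there is no further obstruction:
\begin{quote}
\emph{A separable \Cstar algebra is Morita equivalent to a unital one if and only if its primitive ideal space is quasi-compact and it has no null quasitrace.}
\end{quote}
More precisely, if the primitive ideal space is quasi-compact, then any class in $\K_0(A)$ that is positive on all non-zero quasitraces has a multiple that is the class of a full projection. It follows that $A\otimes\Comp$ has an approximate unit of projections if and only if $A$ is generated by ideals that have quasi-compact primitive ideal space and no null quasitrace (Theorem~\ref{the:apprid}). No simplicity, nuclearity or dimension hypothesis is needed.

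Several special cases are known. For unital algebras, the statement about multiples goes back to Kenneth Goodearl and David Handelman and to Bruce Blackadar and Mikael R\o rdam (\cite{GH,BR}). Algebras without quasitraces are treated by Blackadar and Joachim Cuntz in the simple case (\cite{BC}), and by R\o rdam in the exact, quasi-compact case (\cite[\S2]{Ror2}, building on~\cite{PR}). In the presence of traces, the closest result is due to George Elliott, Guihua Gong, Huaxin Lin and Zhuang Niu, who deal with simple, exact, $\mathcal Z$-stable algebras (\cite[Appendix~A]{EGLN}). The simple exact case of our theorem can be deduced from theirs by tensoring with a UHF algebra. Algebras of proper groupoids are rarely simple, and we need a different argument. We represent a class by two projections that agree near infinity and cut off their common part at many different levels. Averaging over the levels makes the cost of the cut so small that the remainders can be compared in the Cuntz semigroup.

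For a proper groupoid, traces are measures on the space of irreducible representations of the stabilisers. Hence the existence of enough equivariant vector bundles becomes a positivity condition on multiplicities of $\K$-theory classes (Theorem~\ref{the:enough}). This holds for arbitrary compact stabilisers. For totally disconnected stabilisers, we show that the topological obstruction of Emerson and Meyer is the only one: there are enough vector bundles if and only if the primitive ideal space is a union of quasi-compact open subsets (Corollary~\ref{cor:td}). In the cocompact case, this contains the theorems of Wolfgang L\"uck and Bob Oliver for discrete groups (\cite{LO}), of Juliane Sauer for inverse limits of discrete groups (\cite{Sauer}), and of John Pardon for second countable orbispaces (\cite{Pardon}; see~\cite{BL} for another proof for orbifolds).

Our last application concerns groupoids that are not proper. We show that the \Cstar algebra of an \'etale groupoid with quasi-compact orbit space is Morita equivalent to a unital one unless some non-zero invariant measure is null-homologous (Theorem~\ref{the:etale}). The groupoid need not be amenable or Hausdorff. For a foliation~$\Fol$ with oriented $p$-dimensional leaves on a closed manifold~$M$, we obtain (Theorem~\ref{the:foliation}):
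\begin{quote}
\emph{If some closed $p$-form on~$M$ is positive on the leaves, then $C^*(M,\Fol)$ is Morita equivalent to a unital \Cstar algebra. The converse holds if the longitudinal index map is rationally surjective.}
\end{quote}
The classical source of projections in foliation algebras is Alain Connes' construction from a closed transversal (\cite{Connes2}). For $p=1$, a closed form as above yields such a transversal by Sol Schwartzman's theorem (\cite{Schwartzman}). Our result needs none. The Hahn--Banach alternative between closed positive forms and null-homologous foliation cycles is due to Dennis Sullivan (\cite{Sullivan}), and we have used it as a model for the alternative between projections and null traces.

\section{Basic definitions}
\label{sec:definitions}

All \Cstar algebras are complex and separable. We write $A_\Comp\defeq A\otimes\Comp(\ell^2\mathbb N)$, $A^+$ for $A$ with a unit adjoined, $\Ped(A)$ for the Pedersen ideal, and $\her(a)$ for the hereditary subalgebra generated by $a\ge0$. The ideal that corresponds to an open subset $U\subseteq\Prim(A)$ is denoted by $A(U)$.

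The \emph{support} of $a\in A_\Comp$ is the open set of primitive ideals that do not contain~$a$. We call $a$ \emph{full} if its support is $\Prim(A)$. The sets $\{\mathfrak p\mid\norm{a+\mathfrak p}\ge\varepsilon\}$ are quasi-compact for $\varepsilon>0$ (\cite[3.3.7]{Dixmier}). In particular, projections have quasi-compact support. If $\Prim(A)$ is quasi-compact and $a\ge0$ is full, then $(a-\varepsilon)_+$ is full for small $\varepsilon>0$. Recall that $A$ is Morita equivalent to a unital \Cstar algebra if and only if $A_\Comp$ contains a full projection (\cite[Corollary~6.10]{EM}).

We write $a\precsim b$ for Cuntz subequivalence and $[a]$ for the class of $a\in(A_\Comp)_+$ in the Cuntz semigroup $\Cu(A)$. If $b$ is full and $a\in\Ped(A_\Comp)_+$, then $[a]\le k[b]$ for some~$k$.

\begin{definition}
\label{def:quasitrace}
A \emph{quasitrace} on~$A$ is a lower semicontinuous map $\tau\colon(A_\Comp)_+\to[0,\infty]$ that is finite on the Pedersen ideal, is additive on commuting elements, and satisfies $\tau(x^*x)=\tau(xx^*)$. It is a \emph{trace} if it is additive.
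\end{definition}

Thus our quasitraces are the densely finite, lower semicontinuous $2$-quasitraces. On exact \Cstar algebras they are traces (\cite{Haagerup}, \cite[Remark~2.29]{BK}). A \emph{functional} on $\Cu(A)$ is an additive, order preserving map to $[0,\infty]$ that preserves~$0$ and increasing suprema. By \cite[\S4]{ERS}, the formulas
\[
d_\tau[a]=\lim_{n\to\infty}\tau(a^{1/n}),\qquad
\tau(a)=\int_0^\infty d_\tau[(a-t)_+]\dd t
\]
identify quasitraces with the functionals that are finite on $\Ped(A_\Comp)_+$. A quasitrace that vanishes on a full positive element is zero.

We need an explicit form of the pairing with $\K$-theory. A \emph{triple} $(p,q,e)$ consists of projections $p\in\Mat_n(A^+)$ and $q\in\Mat_n(\C)$ and a positive contraction $e\in\Ped(A)$ with
\[
e\cdot(p-q)=p-q,
\]
where $e$ acts diagonally. Then $e$ commutes with $p$ and~$q$, and $[p]-[q]\in\K_0(A)$.

\begin{lemma}
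\label{lem:pairing}
Every class in $\K_0(A)$ is represented by a triple. For each quasitrace~$\tau$, there is a unique homomorphism $\pair{\tau}{\cdot}\colon\K_0(A)\to\R$ with
\[
\pair{\tau}{[p]-[q]}=\tau(pe)-\tau(qe)
\]
for all triples. It is natural for $^*$-homomorphisms, and $\pair{\tau}{[r]}=\tau(r)$ for projections $r\in A_\Comp$.
\end{lemma}

\begin{proof}
Let $a\in A$ be strictly positive. The subalgebras $D_\varepsilon\defeq\her((a-\varepsilon)_+)$ increase as $\varepsilon\searrow0$ and have dense union. So for all small~$\varepsilon$, a given class is of the form $[p]-[q]$ with $q$ scalar and $p-q\in\Mat_n(D_\varepsilon)$. Take $e=g(a)$ for a continuous function $g$ with values in $[0,1]$ that vanishes near~$0$ and is~$1$ on $[\varepsilon,\infty)$. For the class of a projection, we may take $q=0$.

Let $D=\her(c)$ with $c\in\Ped(A)_+$, and let $h\in D_\Comp$ be strictly positive. For $y\in((D^+)_\Comp)_+$, the class of $y^{1/2}hy^{1/2}$ is the largest element of $\Cu(D)$ below~$[y]$. Applying $d_\tau$ to it defines a functional on $\Cu(D^+)$ with the finite value $d_\tau[c]$ at the unit. Hence $\tau|_D$ extends to a quasitrace~$\sigma$ on~$D^+$, which induces a homomorphism $\K_0(D^+)\to\R$. If $(p,q,e)$ is a triple with $e\in D$, then $p\in\Mat_n(D^+)$ and $p(1-e)=q(1-e)$. Additivity on commuting elements gives
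\[
\sigma(p)-\sigma(q)=\tau(pe)-\tau(qe).
\]
So the right hand side is an additive function of the class in $\K_0(D)$. The algebras~$D$ form a directed set with dense union in~$A$, so that $\K_0(A)=\varinjlim\K_0(D)$. This proves existence. The other assertions follow from the formula.
\end{proof}

\begin{definition}
\label{def:null}
A quasitrace~$\tau$ is \emph{null} if $\tau\neq0$ and $\pair{\tau}{\xi}=0$ for all $\xi\in\K_0(A)$.
\end{definition}

\section{Projections from positive \texorpdfstring{$\K$}{K}-theory classes}
\label{sec:main}

\begin{theorem}
\label{the:main}
Let $A$ be a \Cstar algebra with quasi-compact primitive ideal space.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Some positive multiple of $\xi\in\K_0(A)$ is the class of a full projection in~$A_\Comp$ if and only if $\pair{\tau}{\xi}>0$ for all non-zero quasitraces~$\tau$.
\item $A$ is Morita equivalent to a unital \Cstar algebra if and only if it has no null quasitrace.
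\end{enumerate}
\end{theorem}

Both conditions are necessary because a non-zero quasitrace does not vanish on a full projection.

\subsection{Proof of the theorem}
\label{sec:proof_main}

We may assume $A\neq0$. Fix a strictly positive $a\in A$ and $\varepsilon_0>0$ such that $(a-2\varepsilon_0)_+$ is full. Put
\[
b\defeq(a-\varepsilon_0)_+,\qquad
W\defeq\{w\in\Cu(A)\mid w\le k[b]\text{ for some }k\}.
\]
The ordered monoid~$W$ contains the classes of all elements of $\Ped(A_\Comp)_+$, and the full ones among these are order units. Let $S$ be the set of additive, order preserving maps $s\colon W\to[0,\infty)$ with $s[b]=1$. It is convex, compact in the topology of pointwise convergence, and possibly empty.

We use the following form of the Goodearl--Handelman Theorem, taken from \cite[Proposition~2.1]{OPR}. If $y,z\in W$, if $z$ is an order unit, and if $s(y)<s(z)$ for all $s\in S$, then $(k+1)y\le kz$ for some $k\ge1$.

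The elements of~$S$ need not be lower semicontinuous. As in \cite[\S2]{Ror2}, we regularise them.

\begin{lemma}
\label{lem:states}
For $s\in S$, the formula $\tau_s(c)\defeq\int_0^\infty s[(c-t)_+]\dd t$ defines a non-zero quasitrace. Every non-zero quasitrace is a positive multiple of some~$\tau_s$. For $\xi\in\K_0(A)$, the function $\hat\xi(s)\defeq\pair{\tau_s}{\xi}$ is continuous and affine on~$S$.
\end{lemma}

\begin{proof}
Extend $s$ by~$\infty$ to $\Cu(A)$. Then $[c]\mapsto\sup_{t>0}s[(c-t)_+]$ is a functional (\cite[\S4]{ERS}), and it is finite on~$W$. The associated quasitrace is~$\tau_s$, because a monotone function agrees almost everywhere with its right limit. It is non-zero because $[(b-\varepsilon_0)_+]$ is an order unit. If $\tau\neq0$ is a quasitrace, then $s\defeq d_\tau/d_\tau[b]$ belongs to~$S$, and $\tau_s$ is a multiple of~$\tau$.

Let $c\in\Ped(A_\Comp)$ be a positive contraction. Comparing the integral with its Riemann sums gives
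\begin{equation}
\label{eq:Riemann}
\sum_{j=1}^m s[(c-\tfrac jm)_+]\le m\,\tau_s(c)\le\sum_{j=1}^m s[(c-\tfrac{j-1}m)_+].
\end{equation}
The two sums differ by $s[c]$, which is bounded on~$S$. So $s\mapsto\tau_s(c)$ is a uniform limit of continuous affine functions. Now apply Lemma~\ref{lem:pairing}.
\end{proof}

We turn to~(1). Let $\xi$ be positive on all non-zero quasitraces. By Lemma~\ref{lem:states}, there is $\delta>0$ with $\hat\xi\ge\delta$ on~$S$. Represent $\xi$ by a triple $(p,q,e)$. The proof of Lemma~\ref{lem:pairing} allows us to arrange $eb=b$. We also add a direct summand~$1$ to $p$ and~$q$. Then $(pe-t)_+=p(e-t)_+$ is full for $0\le t<1$. For $m\ge2$, let
\[
y\defeq[b]+\sum_{j=1}^m[q(e-\tfrac{j-1}m)_+],\qquad
z\defeq\sum_{j=1}^m[p(e-\tfrac jm)_+].
\]
Then $z$ is an order unit of~$W$, and \eqref{eq:Riemann} yields
\[
s(z)-s(y)\ge m\delta-s\bigl([pe]+[qe]+[b]\bigr)\qquad\text{for all $s\in S$.}
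\]
The last term is bounded independently of $m$ and~$s$. We fix $m$ so large that the right hand side is positive on~$S$. Then $ky\le kz$ for some $k\ge1$.

Let $t_1,\dotsc,t_{km}$ list each of the numbers $\frac1m,\dotsc,\frac mm$ exactly $k$ times. Form the block diagonal matrices
\[
P\defeq\bigoplus_{i=1}^{km}p,\quad
Q\defeq\bigoplus_{i=1}^{km}q,\quad
Y\defeq\bigoplus_{i=1}^{km}q(e-t_i+\tfrac1m)_+,\quad
Z\defeq\bigoplus_{i=1}^{km}p(e-t_i)_+.
\]
We have shown that $Y\oplus b\precsim Z$. Choose $0<\eta<\min\{\frac1m,\varepsilon_0\}$. By \cite[Proposition~2.4]{Ror1}, there is a rectangular matrix~$v$ over~$A$ with
\[
v^*v=(Y-\eta)_+\oplus(b-\eta)_+,\qquad vv^*\in\her(Z).
\]
Choose continuous functions $f_i\colon[0,1]\to[0,1]$ that vanish on $[0,t_i-\frac1m+\eta]$ and are~$1$ on $[t_i,1]$. Then $F\defeq\bigoplus qf_i(e)$ belongs to $\her((Y-\eta)_+)$. Let $v=u\abs v$ be the polar decomposition in the bidual. The matrix $u\cdot\bigl(F\oplus(b-\eta)_+\bigr)^{1/2}$ has entries in~$A$. Its two block columns $w$ and~$w'$ satisfy
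\[
w^*w=F,\qquad w'^*w'=(b-\eta)_+,\qquad w^*w'=0,\qquad ww^*,\,w'w'^*\in\her(Z).
\]
In particular, $Pw=w$ and $Pw'=w'$.

It remains to put back the part at infinity. We do this in the way Blackadar and Cuntz complete a scaling element to an isometry (\cite{BC}). Let
\[
g\defeq\bigoplus_{i=1}^{km}q\bigl(1-f_i(e)\bigr)^{1/2},\qquad V\defeq g+w.
\]
Since $f_i=1$ on $[t_i,1]$, we have $gZ=0$, and hence $gw=0$ and $gw'=0$. Since $f_i(1)=1$ and $e$ acts as a unit on $p-q$, we have $(p-q)(1-f_i(e))^{1/2}=0$, and hence $Pg=g$. Therefore,
\[
V^*V=g^2+F=Q,\qquad PV=V,\qquad V^*w'=0.
\]
So $r\defeq P-VV^*$ is a projection. Modulo matrices over~$A$, we have $V\equiv Q\equiv P$. Thus $r\in A_\Comp$, and
\[
[r]=[P]-[Q]=km\cdot\xi\qquad\text{in $\K_0(A)\subseteq\K_0(A^+)$.}
\]
Finally, $rw'=w'$, so that the ideal generated by~$r$ contains the full element $(b-\eta)_+$. This proves~(1).

To prove~(2), assume that there is no null quasitrace. Then the functions~$\hat\xi$ have no common zero on~$S$. By compactness, the same holds for finitely many of them, say $\hat\xi_1,\dotsc,\hat\xi_l$. These map $S$ onto a compact convex subset of $\R^l\setminus\{0\}$. Some linear form is strictly positive on this subset. We may perturb and rescale it to have integer coefficients~$n_i$. Then (1) applies to $\sum n_i\xi_i$. This finishes the proof of Theorem~\ref{the:main}.

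\subsection{Approximate units of projections}
\label{sec:apprid}

\begin{theorem}
\label{the:apprid}
Let $A$ be a \Cstar algebra. An open subset $U\subseteq\Prim(A)$ is the support of a projection in~$A_\Comp$ if and only if $U$ is quasi-compact and $A(U)$ has no null quasitrace. The algebra~$A_\Comp$ has an approximate unit of projections if and only if such subsets cover $\Prim(A)$.
\end{theorem}

\begin{proof}
A projection with support~$U$ is the same as a full projection in $A(U)_\Comp$. So the first assertion is Theorem~\ref{the:main}. By \cite[Theorem~6.8]{EM}, $A_\Comp$ has an approximate unit of projections if and only if the supports of its projections cover $\Prim(A)$.
\end{proof}

\begin{example}
\label{exa:quasitrace}
Let $C$ be the stable continuous trace algebra over the $3$-sphere whose Dixmier--Douady class is a generator. It has trivial $\K$-theory, so that all its non-zero traces are null. Now let $D$ be a unital \Cstar algebra with a non-zero quasitrace but no non-zero trace, as constructed in~\cite{OpenAI}. Then $C\otimes D$ has quasi-compact primitive ideal space, no non-zero trace, and trivial $\K$-theory. Its quotient~$D_\Comp$ provides a null quasitrace. So we cannot replace quasitraces by traces in Theorem~\ref{the:main}.
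\end{example}

Now let $A$ be liminal, with spectrum $\widehat A\cong\Prim(A)$. Each $\pi\in\widehat A$ maps $A$ onto an algebra of compact operators. So $\xi\in\K_0(A)$ has a \emph{multiplicity} $m_\xi(\pi)\defeq\pi_*(\xi)\in\Z$. Since $A$ is exact, any quasitrace~$\tau$ is a trace. By \cite[\S8.8]{Dixmier}, there is a positive measure~$\mu$ on~$\widehat A$ with $\tau(c)=\int\Tr\pi(c)\dd\mu(\pi)$ for $c\ge0$. Lemma~\ref{lem:pairing} gives
\begin{equation}
\label{eq:multiplicity}
\pair{\tau}{\xi}=\int_{\widehat A}m_\xi(\pi)\dd\mu(\pi).
\end{equation}

\begin{corollary}
\label{cor:liminal}
Let $A$ be liminal and $\xi\in\K_0(A)$. If $m_\xi(\pi)>0$ for all $\pi\in\widehat A$, then a positive multiple of~$\xi$ is the class of a full projection in~$A_\Comp$.
\end{corollary}

\begin{proof}
Represent $\xi$ by a triple $(p,q,e)$. If $\norm{\pi(e)}<1$, then $\pi(p-q)=0$ and so $m_\xi(\pi)=0$. Hence $\widehat A=\{\pi\mid\norm{\pi(e)}\ge1\}$ is quasi-compact. Now use \eqref{eq:multiplicity} and Theorem~\ref{the:main}.
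\end{proof}

\section{Application to proper groupoids}
\label{sec:proper}

Let $\Grd$ be a second countable, locally compact, Hausdorff groupoid with Haar system. Let $X$ be a second countable, locally compact, proper $\Grd$-space whose orbit space $\Omega\defeq\Grd\backslash X$ is compact. Put $B\defeq C^*(\Grd\ltimes X)$.

We recall some facts from \cite[Corollary~5.3 and the proof of Theorem~6.14]{EM}. The algebra~$B$ is a liminal $C(\Omega)$-algebra. The fibre of the continuous map $\widehat B\to\Omega$ over the orbit of~$x$ is the discrete dual of the compact stabiliser~$\Grd_x^x$. Isomorphism classes of equivariant vector bundles on~$X$ correspond to equivalence classes of projections in~$B_\Comp$. The multiplicity of such a projection at an irreducible representation of~$\Grd_x^x$ is the multiplicity of this representation in the fibre at~$x$.

We say that $X$ has \emph{enough vector bundles} if the supports of equivariant vector bundles cover~$\widehat B$. Then \cite[Theorems 6.4 and~6.14]{EM} show that the canonical map
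\[
\VK^*_\Grd(X,X')\to\RK^*_\Grd(X,X')
\]
from the $\K$-theory of equivariant vector bundles to representable $\K$-theory is an isomorphism for all closed invariant subsets $X'\subseteq X$.

\begin{theorem}
\label{the:enough}
The space~$X$ has enough vector bundles if and only if each point of~$\widehat B$ has an open neighbourhood~$U$ such that some class in $\K_0(B(U))$ has positive multiplicity at all points of~$U$. A positive multiple of any such class is an equivariant vector bundle with support~$U$.
\end{theorem}

\begin{proof}
A vector bundle with support~$U$ defines such a class. The converse is Corollary~\ref{cor:liminal} for $B(U)$.
\end{proof}

Pardon suggests at the end of the introduction to~\cite{Pardon} that, for compact Lie stabilisers, the existence of enough vector bundles should be a cohomological matter. Theorem~\ref{the:enough} is a statement of this kind, with $\K$-theory as the cohomology theory. Its advantage is that $\K$-theory classes can be glued by Mayer--Vietoris sequences, as we shall do now.

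\subsection{Totally disconnected stabilisers}
\label{sec:td}

\begin{theorem}
\label{the:regular}
Let $U_0\subseteq\widehat B$ be a quasi-compact open subset that consists of representations with finite image. For $x\in X$, let $L_x\subseteq\Grd_x^x$ be the common kernel of the representations of~$\Grd_x^x$ in~$U_0$. Then $F_x\defeq\Grd_x^x/L_x$ is finite, and there is an equivariant vector bundle on~$X$ whose fibre at each~$x$ is a non-zero multiple of the regular representation $\C[F_x]$.
\end{theorem}

For a closed subset $Z\subseteq\Omega$, let $B|_Z$ be the corresponding quotient of~$B$. By a \emph{bundle over~$Z$}, we mean an equivariant vector bundle on the preimage of~$Z$ in~$X$.

\begin{lemma}
\label{lem:local}
Let $x\in X$ have the orbit $\omega\in\Omega$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every finite-dimensional representation of~$\Grd_x^x$ is the fibre of a bundle over a closed neighbourhood of~$\omega$. Two bundles with isomorphic fibres at~$x$ are isomorphic near~$\omega$.
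\item Two quasi-compact open subsets of $\widehat{B|_Z}$ with the same fibre over $\omega\in Z$ agree near~$\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $B|_{\{\omega\}}$ is the inductive limit of the algebras~$B|_Z$ for the closed neighbourhoods~$Z$ of~$\omega$. The monoid of projections commutes with inductive limits. This gives~(1). The difference of two sets as in~(2) is quasi-compact. So its image in~$\Omega$ is a closed subset that does not contain~$\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:regular}]
The fibres of $U_0\to\Omega$ are quasi-compact and discrete, hence finite. So $F_x$ is finite. Let $U\supseteq U_0$ be the set of all irreducible representations of the groups~$F_x$.

First we solve the problem near the orbit of a given point~$x$. By Lemma~\ref{lem:local}, there are bundles $V$ and~$E$ near this orbit such that $V_x$ is the sum of the representations of~$\Grd_x^x$ in~$U_0$, and $E_x=\C[F_x]$. Let $d\defeq\dim V_x$. Then $V_x\otimes E_x\cong E_x^{\oplus d}$. Since $V_x$ is a faithful representation of the finite group~$F_x$, the representation~$E_x$ is a direct summand in a finite sum of tensor powers of~$V_x$. By Lemma~\ref{lem:local}, both statements remain true at all nearby points~$x'$, the bundle~$E$ has constant rank there, and $V$ has support~$U_0$ there. Thus $L_{x'}$ is the kernel of~$V_{x'}$, and it acts trivially on~$E_{x'}$. The characters satisfy $\chi_{E_{x'}}\cdot(\chi_{V_{x'}}-d)=0$, so that $\chi_{E_{x'}}$ vanishes outside~$L_{x'}$. Hence $E_{x'}$ is a non-zero multiple of $\C[F_{x'}]$.

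In particular, $U$ is locally the support of a bundle. So it is open. Let $J\defeq B(U)$, and put
\[
R(Z)\defeq\K_0(J|_Z)\otimes\Q
\]
for closed subsets $Z\subseteq\Omega$. An element of $R(Z)$ has a fibre in the rational representation ring of~$F_x$ for each $x$ over~$Z$. This ring contains the \emph{idempotent}
\[
\epsilon_x\defeq\frac{[\C[F_x]]}{\abs{F_x}}.
\]
Call $Z$ \emph{good} if some element of $R(Z)$ has the fibres~$\epsilon_x$. We have just seen that every point of~$\Omega$ has a good neighbourhood. Closed subsets of good sets are good.

Let $Z$ be good. All multiplicities of~$\epsilon_x$ are positive. By Corollary~\ref{cor:liminal}, there is a bundle over~$Z$ whose fibres are non-zero multiples of $\C[F_x]$, and $J|_Z$ is Morita equivalent to a unital algebra. So it suffices to show that $\Omega$ is good. It also follows that $\K_0(J|_Z)$ is the Grothendieck group of the bundles over~$Z$ with support in~$U$ (\cite[Proposition~6.3]{EM}). The tensor product of two such bundles is again one. Thus $R(Z)$ is a commutative unital ring, and restriction to closed subsets is multiplicative.

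We claim that elements of $R(Z)$ with vanishing fibres are nilpotent. A multiple of such an element is $[E]-[E']$ for bundles with isomorphic fibres. Lemma~\ref{lem:local} and cut-off functions on~$Z$ give equivariant maps $\varphi_1,\dotsc,\varphi_k\colon E'\to E$ such that at each point one of them is invertible. The tensor product of these $k$ complexes of length one is exact. It splits because the bundles carry invariant inner products. Hence $([E]-[E'])^k=0$.

Idempotents in a commutative ring lift uniquely modulo an ideal of nilpotent elements. So $R(Z)$ contains exactly one idempotent~$\epsilon_Z$ with the fibres~$\epsilon_x$. If $Z_1$ and~$Z_2$ are good, then $\epsilon_{Z_1}$ and~$\epsilon_{Z_2}$ both restrict to $\epsilon_{Z_1\cap Z_2}$. The algebra $J|_{Z_1\cup Z_2}$ is the pull-back of the quotient maps $J|_{Z_i}\to J|_{Z_1\cap Z_2}$. By the Mayer--Vietoris sequence, some element of $R(Z_1\cup Z_2)$ restricts to $\epsilon_{Z_1}$ and~$\epsilon_{Z_2}$. Thus $Z_1\cup Z_2$ is good. Since $\Omega$ is compact, it is good.
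\end{proof}

\begin{corollary}
\label{cor:td}
Assume that all stabilisers in~$X$ are totally disconnected. Then $X$ has enough vector bundles if and only if $\widehat B$ is a union of quasi-compact open subsets. There is an equivariant vector bundle with support~$\widehat B$ if and only if $\widehat B$ is quasi-compact.
\end{corollary}

\begin{proof}
Supports of vector bundles are quasi-compact and open. Irreducible representations of profinite groups have finite image. So Theorem~\ref{the:regular} shows that every quasi-compact open subset is contained in such a support.
\end{proof}

Sauer's counterexample has a spectrum with components homeomorphic to~$\R$ (\cite[Example~6.12]{EM}). Corollary~\ref{cor:td} shows that every cocompact counterexample with totally disconnected stabilisers comes from such a lack of quasi-compact open subsets. If $\Grd\ltimes X$ is \'etale, then $\widehat B$ is quasi-compact, as we shall see below. Theorem~\ref{the:regular} with $U_0=\widehat B$ then gives Pardon's bundle of regular representations on a compact orbispace.

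\section{Application to \'etale groupoids and foliations}
\label{sec:etale}

Let $G$ be a second countable \'etale groupoid whose object space~$T$ is locally compact and Hausdorff. The morphism space need not be Hausdorff. We use the full \Cstar algebra $C^*(G)$. A full projection over it gives one over each quotient, such as the reduced algebra.

Assume that the orbit space is quasi-compact. Then there is $h\in C_c(T)_+$ that is~$1$ on a set meeting all orbits. The ideal generated by $(h-\frac12)_+$ contains $C_0(T)$, and so it is all of $C^*(G)$. Hence $\Prim(C^*(G))$ is quasi-compact. A quasitrace~$\tau$ on $C^*(G)$ restricts to a $G$-invariant Radon measure~$\Lambda_\tau$ on~$T$. Since $h$ is full, $\Lambda_\tau\neq0$ if $\tau\neq0$.

\subsection{Null-homologous measures}
\label{sec:null_homologous}

We test invariant measures on a variant of the geometric cycles of Connes and Georges Skandalis (\cite{CS}).

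\begin{definition}
\label{def:lamination}
An \emph{$N$-dimensional lamination over~$G$} is a second countable, locally compact, Hausdorff space~$M$ with an open covering $(M_i)$ and continuous maps
\[
y\colon M\to\R^N,\qquad t_i\colon M_i\to T,\qquad g_{ij}\colon M_i\cap M_j\to G,
\]
such that $g_{ij}$ has source~$t_j$ and range~$t_i$, $g_{ij}g_{jk}=g_{ik}$, and $(t_i,y)\colon M_i\to T\times\R^N$ is a local homeomorphism.
\end{definition}

Refining the covering, we assume that $(t_i,y)$ identifies $M_i$ with the product of an open subset of~$T$ and an open cube. The fibres of~$t_i$ are the \emph{plaques}. Since $G$ is \'etale, $g_{ij}$ is locally constant on plaques. So the plaques combine to \emph{leaves}, which are oriented smooth $N$-manifolds with the local coordinates~$y$. Open subsets of~$M$ are again laminations over~$G$.

An invariant Radon measure~$\Lambda$ on~$T$ is an invariant transverse measure for~$M$. Leafwise differential forms resolve the sheaf of continuous functions that are locally constant on leaves, and this sheaf contains~$\R$. So a compactly supported sheaf cohomology class $\omega\in H^N_c(M;\R)$ determines a compactly supported leafwise $N$-form~$\alpha$ up to leafwise coboundaries. The Ruelle--Sullivan pairing is
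\[
\pair{\Lambda}{\omega}\defeq\int_M\alpha\dd\Lambda;
\]
in a chart, we integrate first over the plaques and then against~$\Lambda$ (see \cite[Chapters III and~IV]{MS}). It is compatible with extension by zero from open subsets.

\begin{definition}
\label{def:taut}
An invariant Radon measure~$\Lambda$ is \emph{null-homologous} if $\pair{\Lambda}{\omega}=0$ for all laminations~$M$ over~$G$ and all classes~$\omega$ as above. We call $G$ \emph{taut} if the only null-homologous invariant measure is zero.
\end{definition}

For instance, a compact lamination with $N=0$ is a closed transversal, and the class $\omega=1$ computes its measure.

\begin{theorem}
\label{the:etale}
If $G$ is taut and has quasi-compact orbit space, then $C^*(G)$ is Morita equivalent to a unital \Cstar algebra.
\end{theorem}

The main step is the following index formula.

\begin{proposition}
\label{pro:index}
Let $M$ be an $N$-dimensional lamination over~$G$ and $\omega\in H^N_c(M;\Z)$. There are $k\ge1$ and $\xi\in\K_0(C^*(G))$ with
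\[
\pair{\tau}{\xi}=k\cdot\pair{\Lambda_\tau}{\omega}
\]
for all quasitraces~$\tau$ on $C^*(G)$.
\end{proposition}

Since $H^N_c(M;\R)=H^N_c(M;\Z)\otimes\R$, the proposition shows that $\Lambda_\tau$ is null-homologous if $\tau$ is null. So Theorem~\ref{the:etale} follows from Theorem~\ref{the:main}.

Connes' index theorem for measured foliations (\cite{Connes2}) is a formula of this kind for the canonical trace of a transverse measure. It does not suffice here, because $\tau$ need not be linear and need not be determined by~$\Lambda_\tau$. We shall construct $\xi$ in a subhomogeneous algebra, where both difficulties disappear.

\subsection{Proof of the index formula}
\label{sec:proof_index}

Replacing $M$ by $M\times\R$ if necessary, we may assume that $N$ is odd. By the continuity of \v Cech cohomology, $\omega$ is pulled back from a finite complex along a pointed map on the one-point compactification of~$M$. A theorem of Jean-Pierre Serre says that any class of odd degree~$N$ on a finite complex has a positive multiple that is pulled back from the generator of $H^N(\mathbb S^N;\Z)$ (\cite[Chapitre~V]{Serre}). Write $\mathbb S^N=\R^N\cup\{\infty\}$ and replace $M$ by the preimage of~$\R^N$. Thus we may assume that
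\[
k\omega=f^*[\R^N]
\]
for a proper continuous map $f\colon M\to\R^N$. A bounded change of~$f$ does not affect this.

\begin{lemma}
\label{lem:small_leaves}
After a bounded change of~$f$, there are $\delta>0$ and finitely many open subsets $O_i$ of charts~$M_i$ with the following properties. They cover $U\defeq\{\abs f<\delta\}$. Each leaf of the lamination~$U$ that meets~$O_i$ is closed in~$U$ and contained in a single plaque of~$M_i$.
\end{lemma}

Here we allow charts to be repeated. We postpone the proof of the lemma and first deduce the proposition.

Cover the compact set $\{\abs f\le\delta/2\}$ by open boxes
\[
T_a\times E_a\subseteq U\cap O_{i(a)},\qquad a=1,\dotsc,n,
\]
where $T_a\subseteq T$ is open and $E_a$ is a cube. Let $U_a$ be the union of the leaves of~$U$ that meet $T_a\times E_a$. It is open and contained in~$M_{i(a)}$. We replace $U$ by $\bigcup U_a$. Let $Y$ be the set of leaves of~$U$, and let $Y_a$ be the set of leaves in~$U_a$. By Lemma~\ref{lem:small_leaves}, $t_{i(a)}$ induces a bijection $Y_a\cong T_a$, the map~$y$ is an open embedding on each leaf, and $g_{i(a)i(b)}$ is constant on each leaf in $Y_a\cap Y_b$. Define
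\[
R\defeq\{(g_{i(a)i(b)}(\ell),a,b)\mid\ell\in Y_a\cap Y_b\}\subseteq G\times\{1,\dotsc,n\}^2,
\]
where the second factor is the pair groupoid. The cocycle identity shows that $R$ is a subgroupoid. It is open because the maps~$g_{ij}$ are open. We write its elements as $(\ell,a,b)$. Thus $R$ is an \'etale equivalence relation on $\bigsqcup T_a$ with orbit space~$Y$ and with at most $n$ points in each orbit. Extension by zero gives a $^*$-homomorphism
\[
\iota\colon D\defeq C^*(R)\to\Mat_n(C^*(G)).
\]
The algebras $C_0(T_a)$ are corners in~$D$, and together they generate $D$ as an ideal. So the irreducible representations of~$D$ are the representations~$\pi_\ell$ on the finite-dimensional spaces $\ell^2\{a\mid\ell\in Y_a\}$ for $\ell\in Y$. In particular, $D$ is liminal with spectrum~$Y$.

Choose continuous functions $\chi_a\colon U\to[0,1]$ with support in~$U_a$ and $\sum\chi_a^2=1$. The map that sends $u\in U_a\cap U_b$ on the leaf~$\ell$ to $((\ell,a,b),y(u))$ is an open embedding into $R\times\R^N$. For $\varphi\in C_c(U)$, we transport the functions $\chi_a\varphi\chi_b$ along these embeddings and extend them by zero. This defines a $^*$-homomorphism
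\[
\Phi\colon C_0(U)\to C_0(\R^N,D).
\]
For $u\in\ell$, the matrix $\pi_\ell\bigl(\Phi(\varphi)(y(u))\bigr)$ is $\varphi(u)$ times the projection onto the unit vector $(\chi_a(u))_a$. At points outside $y(\ell)$, we get zero. Hence the composite of $\Phi$ with~$\pi_\ell$ acts on $\K$-theory by restriction to the closed subset~$\ell$, followed by extension by zero along $y\colon\ell\to\R^N$.

Pull back the generators of compactly supported $\K$-theory and cohomology of the open ball of radius $\delta/2$ along~$f$, and extend them by zero. This gives classes $\kappa\in\K^N(U)$ and $\omega_0\in H^N_c(U;\Z)$, and $\omega_0$ extends to $k\omega$ on~$M$. Let $\xi'\in\K_0(D)$ correspond to $\Phi_*(\kappa)$ under Bott periodicity. Let $\alpha$ be a leafwise form that represents~$\omega_0$. A self-map of~$\mathbb S^N$ acts on reduced $\K$-theory and on reduced cohomology by the same degree. Therefore, with the appropriate sign of~$\kappa$,
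\[
m_{\xi'}(\pi_\ell)=\deg(f|_\ell)=\int_\ell\alpha\qquad\text{for all $\ell\in Y$.}
\]

Now put $\xi\defeq\iota_*(\xi')$ and let $\tau$ be a quasitrace on $C^*(G)$. The quasitrace $\tau\circ\iota$ on~$D$ is given by a measure~$\mu$ on~$Y$. Evaluating it on $C_c(T_a)$, we see that $\mu|_{Y_a}$ corresponds to $\Lambda_\tau|_{T_a}$. So \eqref{eq:multiplicity} gives
\[
\pair{\tau}{\xi}=\int_Y\int_\ell\alpha\dd\mu(\ell)
=\sum_{a=1}^n\int_{Y_a}\int_\ell\chi_a^2\,\alpha\dd\mu(\ell)
=\int_U\alpha\dd\Lambda_\tau=k\cdot\pair{\Lambda_\tau}{\omega}.
\]
It remains to prove the lemma. We use general position, as in the construction of light maps in dimension theory.

\begin{proof}[Proof of Lemma~\ref{lem:small_leaves}]
Choose finitely many compact boxes $C_i\times I_i\subseteq M_i$, with $C_i\subseteq T$ compact and $I_i$ a closed cube, and closed cubes~$I_i'$ in the interior of~$I_i$, such that the interiors~$O_i$ of $C_i\times I_i'$ cover the compact set $\{\abs f\le2\}$. Consider the following property of a map~$f$:
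\begin{enumerate}
\item[$(P_i)$] there is $\delta>0$ such that, for all $t\in C_i$, no connected subset of $\{y\in I_i\mid\abs{f(t,y)}\le\delta\}$ meets both $I_i'$ and $\partial I_i$.
\end{enumerate}
It is open in the uniform topology. It holds if $f(t,\cdot)$ has finitely many zeros in~$I_i$ for each $t\in C_i$. Indeed, otherwise we get continua joining $I_i'$ to $\partial I_i$ for $\delta\to0$. A subsequence converges in the Hausdorff metric to a continuum of zeros in one plaque, and this continuum is infinite.

We claim that $(P_i)$ is dense. Take a fine partition of unity $\lambda=(\lambda_1,\dotsc,\lambda_r)$ on~$C_i$ and points $t_j$ in the support of~$\lambda_j$. Then $f(t,y)$ is uniformly close to $\sum\lambda_j(t)f(t_j,y)$ on $C_i\times I_i$. This sum has the form $F(\lambda(t),y)$ for a continuous map $F\colon\Delta^{r-1}\times I_i\to\R^N$. Approximate $F$ by a map~$F'$ that is affine on the simplices of a fine linear triangulation. In each simplex, the directions parallel to~$I_i$ form a space of dimension at most~$N$. So for generic values at the vertices, the linear part of~$F'$ is injective on each of these spaces. Then $F'(s,\cdot)$ is finite-to-one for all $s\in\Delta^{r-1}$. By the Tietze Extension Theorem, the small change from $f$ to $F'(\lambda(t),y)$ extends from the box to a small change on~$M$.

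Hence a change of~$f$ of norm less than~$1$ achieves all the properties $(P_i)$, with a common $\delta<1$. Then the sets~$O_i$ cover~$U$. A leafwise path in~$U$ that starts in $\{t\}\times I_i'$ cannot reach $\{t\}\times\partial I_i$. So a leaf of~$U$ that meets $\{t\}\times I_i'$ lies in $\{t\}\times I_i$. It is a connected component of $U\cap(\{t\}\times I_i)$ and therefore closed in~$U$.
\end{proof}

\subsection{Foliations}
\label{sec:foliations}

Let $\Fol$ be a smooth foliation with oriented $p$-dimensional leaves on a manifold~$M$. Restricting the holonomy or the monodromy groupoid to a complete transversal~$T$ gives an \'etale groupoid~$G$. Its invariant Radon measures are the invariant transverse measures of~$\Fol$. Each of them defines a Ruelle--Sullivan functional $C_\Lambda\colon H^p_c(M;\R)\to\R$.

\begin{lemma}
\label{lem:thicken}
If $\Lambda$ is null-homologous, then $C_\Lambda=0$.
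\end{lemma}

\begin{proof}
Small foliation charts and leafwise paths provide submersions $t_i\colon M_i\to T$ and a cocycle $(g_{ij})$ with values in~$G$. Embed $M$ in some~$\R^N$, and let $\nu_x\subseteq\R^N$ be the orthogonal complement of the tangent space to the leaf at~$x$. These spaces form an oriented vector bundle~$\nu$ over~$M$. The maps $(x,v)\mapsto(t_i(x),x+v)$ are local diffeomorphisms to $T\times\R^N$ on a neighbourhood~$M'$ of the zero section of~$\nu$. Thus $M'$ is a lamination over~$G$. Let $\theta$ be a Thom form for~$\nu$ with support in~$M'$. For a closed $p$-form~$\omega$ on~$M$ with compact support, Fubini's Theorem gives $\pair{\Lambda}{[\omega\wedge\theta]}=\pm C_\Lambda[\omega]$.
\end{proof}

If $M$ is closed, then $\Fol$ is called \emph{homologically taut} if some closed $p$-form is positive on the leaves. By Sullivan's theorem (\cite{Sullivan}), this happens if and only if $C_\Lambda\neq0$ for all non-zero invariant transverse measures~$\Lambda$. Let $C^*(M,\Fol)$ be the reduced \Cstar algebra of the holonomy groupoid, and let
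\[
\Ind\colon\K^0(T^*\Fol)\to\K_0(C^*(M,\Fol))
\]
be the longitudinal index map (\cite{Connes2,CS}).

\begin{theorem}
\label{the:foliation}
Let $\Fol$ be a smooth foliation with oriented leaves on a closed manifold~$M$. If $\Fol$ is homologically taut, then $C^*(M,\Fol)$ is Morita equivalent to a unital \Cstar algebra. The converse holds if $\Ind$ is rationally surjective.
\end{theorem}

\begin{proof}
If $\Fol$ is homologically taut, then $G$ is taut by Lemma~\ref{lem:thicken}. Its orbit space is a quotient of~$M$ and hence quasi-compact. Theorem~\ref{the:etale} applies, and $C^*(M,\Fol)$ is Morita equivalent to a quotient of $C^*(G)$ by~\cite{HS}.

Otherwise, there is $\Lambda\neq0$ with $C_\Lambda=0$. It defines a non-zero trace~$\tau_\Lambda$ on $C^*(M,\Fol)$. Connes' index theorem (\cite{Connes2}) says that $\pair{\tau_\Lambda}{\Ind\sigma}$ is the value of~$C_\Lambda$ on a class in $H^p(M;\R)$, built from the Chern character of~$\sigma$ and the Todd class of the leaves. So $\tau_\Lambda$ vanishes on the range of $\Ind$. If $\Ind$ is rationally surjective, then $\tau_\Lambda$ is null, and there is no full projection.
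\end{proof}

The first assertion applies, for instance, to any foliation with complex leaves on a compact K\"ahler manifold, using a power of the K\"ahler form. If the holonomy groupoid is Hausdorff and the holonomy covers of the leaves are contractible, then $\Ind$ is the Baum--Connes assembly map. It is then invertible for amenable foliations by Jean-Louis Tu's theorem (\cite{Tu}), so that Theorem~\ref{the:foliation} is an equivalence for them. This covers free actions of simply connected solvable Lie groups, and in particular Connes' projectionless algebras of flows (\cite{Connes1}).

Some hypothesis is needed for the converse. The Hopf fibration of~$\mathbb S^3$ is not homologically taut, but its algebra is $C(\mathbb S^2)_\Comp$. Its groupoid is taut in the sense of Definition~\ref{def:taut}.

\begin{example}
\label{exa:no_transversal}
We describe a taut groupoid without closed transversals. Let $\Sigma_g$ be the closed oriented surface of genus~$g$, and let $\Gamma\defeq\pi_1(\Sigma_3)$. Collapsing one handle to a circle gives a surjection $\Gamma\to\pi_1(\Sigma_2)*\Z$. Let the first factor act on the hyperbolic plane~$\mathbb H$ as a cocompact Fuchsian group, and the second one by an irrational rotation. The resulting representation $\varrho\colon\Gamma\to\mathrm{PSL}_2(\R)$ has dense image and Euler number~$\pm2$.

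By density, the action is minimal, and the area measure~$\Lambda$ is the only invariant Radon measure up to scalars. The groupoid $\Gamma\ltimes\mathbb H$ is the monodromy groupoid of the flat bundle $(\widetilde\Sigma_3\times\mathbb H)/\Gamma$, restricted to a fibre. The value of~$C_\Lambda$ on the Poincar\'e dual of a section is $\pm2\pi$ times the Euler number. So $\Gamma\ltimes C_0(\mathbb H)$ is Morita equivalent to a unital algebra by Lemma~\ref{lem:thicken} and Theorem~\ref{the:etale}.

A connected closed transversal would be a closed hyperbolic surface whose holonomy factors through~$\varrho$. Its fundamental group would embed in~$\Gamma$. It would have finite index, because subgroups of infinite index in~$\Gamma$ are free. Then $\varrho(\Gamma)$ would be discrete, which it is not.
\end{example}

\section{Conclusion}
\label{sec:conclusion}

Whether a stable \Cstar algebra has an approximate unit of projections is decided by its primitive ideal space and by the pairing between quasitraces and $\K_0$ for its ideals. For proper groupoids, this turns the construction of equivariant vector bundles into a problem about $\K$-theory classes. For \'etale groupoids, it produces projections out of homological data.

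Two problems remain. First, our results on vector bundles assume a compact orbit space. The multiple in Theorem~\ref{the:main} depends on the algebra, and we do not control it along an exhaustion of a non-cocompact action. Secondly, we have proved a converse to Theorem~\ref{the:etale} only for foliations of closed manifolds with rationally surjective index map. We expect that an amenable \'etale groupoid is taut whenever its \Cstar algebra is Morita equivalent to a unital one.

\end{document}
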